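# The boundary of the higher-dimensional Young graph

Claude

*Autonomous unpublished manuscript*

## Abstract

A $d$-dimensional Young diagram is a finite order ideal in $\mathbb N^d$. For $d=2$, the ratio $\dim(\lambda/\mu)/\dim\lambda$ of numbers of standard tableaux is given by a shifted Schur function, and its asymptotics yields Thoma's classification of the characters of $S(\infty)$. For $d\ge3$ no comparable formula is known, even for $\dim\lambda$.

We prove the three basic theorems of the asymptotic theory for every $d$. First, the ratios converge exactly when the uniform measures on the boxes of $\lambda$ converge on $(\mathbb N\cup\{\infty\})^d$. This describes all central measures on the $d$-dimensional Young graph and solves a problem of Vershik. In particular, there is a unique Plancherel measure in each dimension. Second, every ergodic central measure has a limit shape. Third, the diagrams with the most standard tableaux have the same limit shape as the Plancherel measure.

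## Contents

Introduction

1. Thinning of diagrams
2. Persistence of frequencies
3. The entropy constant and the Wulff shape
4. Variational principle
5. Relaxation Theorem
6. Dimension of skew diagrams and central measures
7. Diagrams of maximal dimension
8. Concluding remarks

References

## Introduction

### 1. Shifted Schur functions and the dimension of skew diagrams

For Young diagrams $\mu$ and $\lambda$ with $k$ and $n$ boxes, let $\dim\lambda/\mu$ be the number of standard tableaux of shape $\lambda/\mu$. It is zero unless $\mu\subset\lambda$. Okounkov and Olshanski [OO, Theorem 8.1] proved that

$$s^*_\mu(\lambda)=n(n-1)\cdots(n-k+1)\,\frac{\dim\lambda/\mu}{\dim\lambda},\tag{0.1}$$

where $s^*_\mu$ is the shifted Schur function.

Their motivation was asymptotic character theory. Vershik and Kerov [VK2] showed that the ratio in (0.1) converges for all $\mu$ if and only if the row and column lengths of $\lambda$, divided by $n$, converge. The limits correspond to Thoma's characters of $S(\infty)$ [T]. Formula (0.1) gives a short proof of this theorem, see [KOO].

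### 2. Diagrams of higher dimension and Vershik's problem

Give $\mathbb N^d=\{1,2,\dots\}^d$ the coordinatewise order. A *diagram* is a finite order ideal of $\mathbb N^d$. For $d=3$ this is a plane partition. For a finite set $Q\subset\mathbb N^d$, let $\dim Q$ be the number of its linear extensions, which we call *standard tableaux*.

A *harmonic function* is a function $\varphi\ge0$ on diagrams such that

$$\varphi(\varnothing)=1,\qquad \varphi(\mu)=\sum_{\nu\supset\mu,\ |\nu|=|\mu|+1}\varphi(\nu).\tag{0.2}$$

It defines a *central measure* on infinite paths $\varnothing=\nu(0)\subset\nu(1)\subset\cdots$, where $|\nu(m)|=m$: every initial segment ending at $\mu$ has probability $\varphi(\mu)$. Extreme harmonic functions correspond to *ergodic* central measures.

Vershik posed the problem of describing these measures for $d\ge3$ and proposed frequencies as parameters. He solved it for the one-dimensional measures, whose growth takes place along rows [V]. The problem includes finding an analogue of the Plancherel measure and its limit shape. See [VP] for numerical experiments and [BL] for central measures on general posets. To our knowledge, neither the uniqueness of such a measure nor the existence of its limit shape was known for any $d\ge3$.

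### 3. The set $\Omega_d$ and the Wulff shape

Let $\overline{\mathbb N}=\mathbb N\cup\{\infty\}$ be the one-point compactification. For a nonempty diagram $\lambda$, let $\omega_\lambda$ be the uniform probability measure on its boxes, viewed as a measure on $\overline{\mathbb N}^d$. For $b\in\overline{\mathbb N}^d$ put $S(b)=\{i:b_i=\infty\}$.

Denote by $\Omega_d$ the set of probability measures $\omega$ on $\overline{\mathbb N}^d\setminus\mathbb N^d$ such that

$$\omega(b)\ge\omega(b')\quad\text{whenever } b\le b' \text{ and } S(b)=S(b').\tag{0.3}$$

It carries the weak topology. For $d=2$ this is the Thoma simplex, with $\alpha_i=\omega(i,\infty)$, $\beta_j=\omega(\infty,j)$ and $\gamma=\omega(\infty,\infty)$.

Throughout, "increasing" means weakly increasing. For $a\in[0,\infty)^d$, let $Z_L(a,\varepsilon)$ be the volume of the set of increasing functions $f:\{1,\dots,L\}^d\to\mathbb R$ with $|f(x)-a\cdot x|\le\varepsilon L$. Put

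$$\Phi(a)=\inf_{\varepsilon>0}\ \limsup_{L\to\infty}Z_L(a,\varepsilon)^{1/L^d},\qquad N(x)=\inf_{a\in(0,\infty)^d}\frac{a\cdot x}{\Phi(a)},\tag{0.4}$$

where $x\in(0,\infty)^d$. The set $\{N\le1\}$ turns out to be bounded, with volume $c_d>0$. Put

$$w=c_dN^d,\qquad W_d=\{w\le1\},\qquad W_d(t)=\{x\in\mathbb N^d:w(x)\le t\}.\tag{0.5}$$

We call $W_d$ the *Wulff shape*. It has volume 1, and its complement in the orthant is convex.

Finally, for $\omega\in\Omega_d$ and $b\notin\mathbb N^d$, with $S=S(b)$, put

$$W^b(t)=\{x:\ x_i=b_i \text{ for } i\notin S,\ \ (x_i)_{i\in S}\in W_{|S|}(\omega(b)t)\},\qquad W_\omega(t)=\bigcup_bW^b(t).\tag{0.6}$$

### 4. Main results

**I. Dimension of skew diagrams** (Theorem 6.5). Let $|\lambda^n|\to\infty$. The limits

$$s_\mu(\omega)=\lim_{n\to\infty}\frac{\dim\lambda^n/\mu}{\dim\lambda^n}\tag{0.7}$$

exist for all $\mu$ if and only if $\omega_{\lambda^n}$ converges to some $\omega\in\Omega_d$. They depend only on $\omega$, and do so continuously. Thus, if (0.1) is taken as the definition of $s^*_\mu$ in dimension $d$, then $s^*_\mu$ still has a highest term, which is a function on $\Omega_d$.

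**II. Thoma's theorem in dimension $d$** (Theorem 6.6). The extreme harmonic functions are exactly the functions $\mu\mapsto s_\mu(\omega)$, $\omega\in\Omega_d$. Every harmonic function is a unique mixture of them.

**III. Limit shapes** (Theorem 6.4). Under the central measure $P_\omega$ with parameter $\omega$,

$$|\nu(m)\,\triangle\,W_\omega(m)|=o(m)\quad\text{almost surely}.\tag{0.8}$$

In particular, there is exactly one central measure under which every hyperplane $x_i=r$ has frequency zero. This is the *Plancherel measure*, and its limit shape is $W_d$.

**IV. Maximal dimension** (Theorem 7.1). We have

$$\max_{|\lambda|=n}\dim\lambda=(n!)^{1-1/d}\,\bigl(d\,c_d^{1/d}/e\bigr)^{n}\,e^{o(n)}.\tag{0.9}$$

Diagrams attaining the maximum within a factor $e^{o(n)}$ have limit shape $W_d$.

For $d=2$, the Plancherel case of III and statement IV are the theorems of Logan–Shepp [LS] and Vershik–Kerov [VK1], [VK3].

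### 5. Notes

The proof follows a random tableau of a large diagram backwards in time. This process contracts the distance $|\lambda\triangle\mu|$ (section 1) and nearly preserves frequencies (section 2). It also drives any diagram of bounded proportions to the Wulff shape (sections 3–5). These three facts are combined in section 6.

Several ingredients come from earlier work.

- The FKG inequality was applied to linear extensions by Shepp [She], and Lemma 1.1 is a relative of Fishburn's inequality [F].
- Bufetov and Gorin [BG] connected Thoma's theorem with a different monotonicity, for the dominance order.
- Sections 3 and 4 follow the usual pattern of variational principles for random surfaces [CKP], [Sh]. For planar tableaux see [Su], [MPT].
- For the Wulff construction in combinatorics see [Shl]. Solving an anisotropic equation by a power of the dual norm is a familiar device, see [FK].
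- The passage from I to II is the ergodic method of [VK2].

## 1. Thinning of diagrams

Let $Q$ be a finite poset. A *filter* is the complement of an ideal. The *order polytope* $\mathcal O(Q)$ is the set of increasing functions $Q\to[0,1]$. Its volume is $v(Q)=\dim Q/|Q|!$, see [St].

Let $f_Q$ be a uniform random point of $\mathcal O(Q)$. For $0\le u\le1$ we call the random ideal

$$Q_u=\{x\in Q:f_Q(x)\le u\}$$

the *thinning* of $Q$.

The set of values of $f_Q$ is that of $|Q|$ independent uniform points, and their order is an independent uniform standard tableau. Hence $|Q_u|$ is binomial. For diagrams with $|\lambda|=n$ and $|\mu|=k$,

$$\mathbb P(\lambda_u=\mu)=\binom nk u^k(1-u)^{n-k}\,\dim\mu\;\frac{\dim\lambda/\mu}{\dim\lambda}.\tag{1.1}$$

Given $Q_u$ and the values of $f_Q$ outside it, the function $f_Q/u$ is uniform on $\mathcal O(Q_u)$. So $Q_u$ is a Markov process as $u$ decreases, and $(Q_u)_{u'}$ has the law of $Q_{uu'}$.

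**Lemma 1.1.** *Let $I$ be an ideal and $F$ a filter of $Q$. There is a coupling with $f_Q\le f_I$ on $I$, and one with $f_Q\ge f_F$ on $F$. In these couplings*

$$I_u\subset Q_u,\qquad Q_u\cap F\subset F_u.\tag{1.2}$$

*Proof.* The polytope $\mathcal O(I)$ is closed under pointwise maxima and minima. By the FKG inequality [KR], increasing functions of $f_I$ are therefore nonnegatively correlated.

Given $f_Q$ outside $I$, its restriction to $I$ is distributed as $f_I$ conditioned on a system of upper bounds. This is a decreasing event, so the restriction is stochastically smaller than $f_I$. Strassen's theorem [Str] turns this domination into a coupling. The case of $F$ is dual. ∎

For random finite sets $A,B$, let $\rho(A,B)$ be the infimum of $\mathbb E|A\triangle B|$ over all couplings. This metric on laws dominates the total variation distance.

**Corollary 1.2.** *For any two diagrams, $\rho(\lambda_u,\mu_u)\le u\,|\lambda\triangle\mu|$.*

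*Proof.* If $\mu\subset\lambda$, couple so that $\mu_u\subset\lambda_u$ and compare expected sizes. In general, pass through $\lambda\cap\mu$. ∎

**Corollary 1.3.** *For any finite set $A$, the variance of $|\lambda_u\triangle A|$ is at most $u|\lambda|$.*

*Proof.* For $u\le y\le1$ put $H_y(\mu)=\mathbb E|\mu_{u/y}\triangle A|$. As $y$ decreases from 1 to $u$, the process $H_y(\lambda_y)$ is a bounded martingale with piecewise smooth paths, ending at $|\lambda_u\triangle A|$. Its final variance is the expected sum of its squared jumps.

Jumps occur only at the values of $f_\lambda$. By Corollary 1.2, a jump at $y$ has size at most $u/y$. So the variance is at most $|\lambda|\int_u^1(u/y)^2dy\le u|\lambda|$. ∎

We also need two elementary bounds.

**Lemma 1.4.**

1. *If $Q$ is split into subsets $Q^j$, then $v(Q)\le\prod v(Q^j)$. If $|Q|=m$ and $Q$ is a union of at most $h$ chains, then $v(Q)\le(eh/m)^m$.*
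2. *A diagram with $n$ boxes in $\mathbb N^d$ is a union of at most $2d\,n^{1-1/d}$ chains.*

*Proof.* (1) Dropping inequalities increases the volume. A chain with $l$ elements has $v=1/l!\le(e/l)^l$. Now use the convexity of $l\log l$.

(2) Through each box draw the line in the direction of one of its largest coordinates. For a line so drawn, either all its fixed coordinates are at most $n^{1/d}$, or it contains more than $n^{1/d}$ boxes of the diagram. In each direction there are at most $n^{1-1/d}$ lines of either kind. ∎

## 2. Persistence of frequencies

For a filter $F\subset\mathbb N^d$ put

$$\delta_F(\lambda,u)=u|\lambda\cap F|-\mathbb E|\lambda_u\cap F|=\mathbb E|\lambda_u\setminus F|-u|\lambda\setminus F|.\tag{2.1}$$

In the coupling (1.2), this is the expected size of $(\lambda\cap F)_u\setminus\lambda_u$. In particular $\delta_F\ge0$. In this section $C$ denotes constants depending only on $d$.

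**Theorem 2.1 (Persistence Theorem).** *Let $F=\{x:x_i>r_i\text{ for all }i\}$, with integers $0\le r_i\le r$. Then*

$$\delta_F(\lambda,u)\le C\,r^{1/7}\,(u|\lambda|)^{1-1/(7d)}.\tag{2.2}$$

The bound depends on the expected size of $\lambda_u$, not on the size of $\lambda$. It rests on the fact that the slices of a thin shape are almost independent.

Let $d\ge2$ and $|\lambda|=n$. The slices $\lambda^j=\{y\in\mathbb N^{d-1}:(j,y)\in\lambda\}$ decrease with $j$. For a positive integer $h$ put

$$\pi=\lambda^{h+1},\qquad Q=\lambda\setminus(\mathbb N\times\pi),\qquad Q^j=\lambda^j\setminus\pi\quad(1\le j\le h).\tag{2.3}$$

Then $Q$ is a filter of $\lambda$ with slices $Q^j$, and $|\pi|\le n/h$.

**Lemma 2.2.** *If $h\le2n^{1/d}$, then for every positive integer $M$*

$$\log\frac{\prod_jv(Q^j)}{v(Q)}\le\frac{nh}M+Cn\Bigl(\frac M{n^{1/d}}\Bigr)^{1/2}.\tag{2.4}$$

*Proof.* Each $Q^{j+1}$ is an ideal of $Q^j$. By Lemma 1.1 we can couple the functions $f^j=f_{Q^j}$ so that $f^j\le f^{j+1}$ on $Q^{j+1}$.

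Let $\mathcal N_j$ be the number of increasing maps $Q^j\to\{0,\dots,M-1\}$, and let $p_j$ be the law of $\lfloor Mf^j\rfloor$. The entropy of $p_j$ is at most $\log\mathcal N_j$, so

$$\mathbb E\sum_j-\log p_j(\lfloor Mf^j\rfloor)\le\sum_j\log\mathcal N_j.$$

Hence there are deterministic maps $\phi^j$, with $\phi^j\le\phi^{j+1}$ on $Q^{j+1}$, such that $\prod p_j(\phi^j)\ge\prod\mathcal N_j^{-1}$.

Now take arbitrary $f^j\in\mathcal O(Q^j)$ with $\lfloor Mf^j\rfloor=\phi^j$. They satisfy $f^j\le f^{j+1}+1/M$. Therefore the function

$$(j,y)\mapsto\frac{f^j(y)+j/M}{1+h/M}$$

belongs to $\mathcal O(Q)$. Comparing volumes gives

$$v(Q)\ge(1+h/M)^{-n}\prod_jv(Q^j)/\mathcal N_j.$$

It remains to bound $\mathcal N_j$. By Lemma 1.4(2) and concavity, the slices split into at most

$$2d\,h\,(n/h)^{1-1/(d-1)}\le4d\,n^{1-1/d}$$

chains in total. A chain with $l$ elements carries at most $\binom{l+M}{l}\le e^{2\sqrt{lM}}$ increasing maps. By the Cauchy–Schwarz inequality,

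$$\sum_j\log\mathcal N_j\le2\bigl(M\cdot n\cdot4d\,n^{1-1/d}\bigr)^{1/2}.\qquad∎$$

*Proof of Theorem 2.1.* We have $\delta_{F\cap F'}+\delta_{F\cup F'}=\delta_F+\delta_{F'}$, and all four terms are nonnegative. So it suffices to treat $F=\{x_1>r\}$ with $r\ge1$.

Put $n=|\lambda|$ and $\kappa=r/n^{1/d}$. We first show that, for all $u$,

$$\delta_F(\lambda,u)\le Cn\kappa^{1/7}.\tag{2.5}$$

This is clear if $\kappa\ge1$. It is also clear if $d=1$, since then $\delta_F\le r$. Otherwise take

$$h=\lceil\kappa^{6/7}n^{1/d}\rceil,\qquad M=\lceil\kappa^{4/7}n^{1/d}\rceil.$$

By Lemma 2.2, the law of $f_Q$ is the law of independent slices conditioned on an event of probability $\Pi\ge\exp(-Cn\kappa^{2/7})$.

Let $X$ count the boxes of $Q\setminus F$ with value at most $u$. For independent slices, $X$ is binomial with mean $u|Q\setminus F|$. Jensen's inequality and Hoeffding's bound give, for the conditioned law and any $y>0$,

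$$\exp\bigl(y(\mathbb EX-u|Q\setminus F|)\bigr)\le\Pi^{-1}e^{y^2n/8}.$$

Choosing $y=\kappa^{1/7}$, we get $\mathbb EX\le u|Q\setminus F|+Cn\kappa^{1/7}$. Since $Q$ is a filter of $\lambda$, (1.2) gives

$$\mathbb E|\lambda_u\setminus F|\le r|\pi|+\mathbb EX.$$

As $r|\pi|\le rn/h\le n\kappa^{1/7}$, this proves (2.5).

Now put $B(u)=u^{-1}\mathbb E|\lambda_u\setminus F|$, and let $y/2\le y'\le y\le1$. Apply (2.5) to the diagram $\lambda_y$ with thinning parameter $y'/y$. By Jensen's inequality,

$$B(y')-B(y)\le Cn\,r^{1/7}(yn)^{-1/(7d)}.$$

Summing over $y=1,\frac12,\frac14,\dots$ down to $u$ gives $B(u)-B(1)\le Cn\,r^{1/7}(un)^{-1/(7d)}$. This is (2.2). ∎

## 3. The entropy constant and the Wulff shape

We write $|x|_1=x_1+\dots+x_d$.

**Lemma 3.1 (Gluing).** *Let $G$ be an increasing function on a finite set $Q\subset\mathbb N^d$, and let $\Delta,\gamma>0$. Let $C_j\subset Q$ be disjoint sets such that $G(y)-G(x)\ge2\Delta$ whenever $x<y$ lie in different sets $C_j$. Let $A_j$ be a measurable set of increasing functions on $C_j$, all within $\Delta$ of $G$.*

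*Then the increasing functions $f$ on $Q$ with $|f(x)-G(x)|\le\Delta+\gamma(|x|_1+1)$ have volume at least*

$$\gamma^{|Q\setminus\bigcup C_j|}\prod_j\operatorname{vol}A_j.$$

*Proof.* Elements of the sets $A_j$ combine into an increasing function $f_0$ on $\bigcup C_j$. Put

$$f_1(x)=\max\Bigl(G(x)-\Delta,\ \max_{y\le x,\ y\in\bigcup C_j}f_0(y)\Bigr).$$

This is an increasing extension of $f_0$ to $Q$, within $\Delta$ of $G$.

Let $\xi:Q\to[0,1]$ vanish on $\bigcup C_j$. Then $f(x)=f_1(x)+\gamma(|x|_1+\xi(x))$ is increasing. Fubini's theorem gives the stated volume for the set of these functions. ∎

**Proposition 3.2.** *For every $\varepsilon>0$,*

$$\liminf_{L\to\infty}Z_L(a,\varepsilon)^{1/L^d}\ge\Phi(a).\tag{3.1}$$

*The function $\Phi$ is continuous, increasing and homogeneous of degree 1. Moreover,*

$$\Phi(a+a')\ge\Phi(a)+\Phi(a'),\qquad\min_ia_i\le\Phi(a)\le e\min_ia_i.\tag{3.2}$$

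*Proof.* Homogeneity follows by scaling. The functions $a\cdot x+\xi(x)\min a_i$ with $0\le\xi\le1$ are increasing, which gives the lower bound for $\Phi$. Keeping only the inequalities along lines in direction $i$ gives $Z_L^{1/L^d}\le e(a_i+2\varepsilon)$, and hence the upper bound.

For (3.1) we may assume $\min a_i>0$. Take a small $\eta>0$ and a large $l$ with $Z_l(a,\eta)^{1/l^d}\ge\Phi(a)-\eta$. Fill $\{1,\dots,L\}^d$ with a grid of cubes of side $l$, separated by gaps of width $\lceil2\eta l/\min a_i\rceil$.

Apply Lemma 3.1 with $G=a\cdot x$, $\Delta=\eta l$ and $\gamma=\varepsilon/(2d)$. The left side of (3.1) is then at least $(\Phi(a)-\eta)^{1-\vartheta}\gamma^\vartheta$, where $\vartheta$ is the density of the gaps. Letting $\eta\to0$ and $l\to\infty$ gives $\vartheta\to0$ and proves (3.1).

By the Brunn–Minkowski inequality,

$$Z_L(a+a',2\varepsilon)^{1/L^d}\ge Z_L(a,\varepsilon)^{1/L^d}+Z_L(a',\varepsilon)^{1/L^d}.$$

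Together with (3.1) this gives superadditivity. Hence $\Phi$ is increasing and concave. It is continuous in the open orthant by concavity, and on the boundary by the upper bound in (3.2). ∎

It follows that $N$ is concave, increasing and homogeneous of degree 1, and that

$$e^{-1}|x|_1\le N(x)\le|x|_1.$$

So the definitions (0.5) make sense. The set $\{w\le t\}$ has volume $t$. The diagram $W_d(t)$ has at most $t$ boxes, and $t-o(t)$ boxes as $t\to\infty$.

**Proposition 3.3.** *Let $w$ be differentiable at $x\in(0,\infty)^d$. Then, for $a\in[0,\infty)^d$,*

$$\Phi(\nabla w)=d\,c_d^{1/d}\,w^{1-1/d},\qquad\frac{\Phi(a)}{\Phi(\nabla w)}\le\frac{x\cdot a}{x\cdot\nabla w}.\tag{3.3}$$

*If $\Phi(a)>0$ and equality holds, then $a$ is proportional to $\nabla w(x)$.*

*Proof.* By definition, $a\cdot y\ge\Phi(a)N(y)$ for all $y$. If equality holds at $y=x$, then $a=\Phi(a)\nabla N(x)$. The infimum defining $N(x)$ is attained, because $a\cdot x$ tends to infinity with $a$ on the closed set $\{\Phi=1\}$. Hence $\Phi(\nabla N(x))=1$. Now substitute $w=c_dN^d$ and use $x\cdot\nabla N=N$. ∎

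## 4. Variational principle

A *profile* is an increasing function $g:(0,\infty)^d\to[0,1]\cup\{2\}$ whose *domain* $D(g)=\{g\le1\}$ is bounded. The value 2 only marks the complement of the domain. For subsets of $\mathbb R^d$, the symbol $|\cdot|$ denotes volume.

Let $\mathcal G_K$ be the set of profiles with domain in $(0,K]^d$, with the $L^1$ distance. It is compact by Helly's selection theorem. The boundary of a domain has measure zero. We use the theorem that an increasing function of several real variables is differentiable almost everywhere [CC]. The symbol $\nabla g$ always denotes this pointwise gradient.

The *entropy* of a profile is

$$\mathcal E(g)=\int_{D(g)}\log\Phi(\nabla g)\,dx\in[-\infty,\infty).\tag{4.1}$$

It is well defined because $\Phi(\nabla g)\le e\,\partial_1g$ is integrable.

For $f\in\mathcal O(\lambda)$ and $R>0$, define a profile by $f^R(x)=f(\lceil Rx\rceil)$ if $\lceil Rx\rceil\in\lambda$, and $f^R(x)=2$ otherwise. Its domain is denoted by $R^{-1}\lambda$.

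**Lemma 4.1.** *Let $g$ be differentiable at $z$, with tangent affine function $\ell$, and let $\varepsilon>0$. Every sufficiently small cube $C$ centred at $z$, of side $h$, has the following property: each profile $g'$ close enough to $g$ in $L^1$ satisfies $|g'-\ell|\le\varepsilon h$ on $C$.*

*Proof.* For small $h$ we have $|g-\ell|\le\varepsilon h/3$ on the doubled cube. The value $g'(x)$ lies between the averages of $g'$ over $x-[0,\eta h]^d$ and $x+[0,\eta h]^d$. Choose $\eta<1/2$ so small that $\ell$ varies by less than $\varepsilon h/3$ on these sets. Then take $\|g'-g\|_1\le(\eta h)^d\,\varepsilon h/3$. ∎

In the next two propositions $R\to\infty$ along a sequence, $\lambda=\lambda(R)$ is a diagram in $(0,KR]^d$, and $g\in\mathcal G_K$.

**Proposition 4.2.** *Let $A_R\subset\mathcal O(\lambda)$ be nonempty measurable sets with $\sup_{f\in A_R}\|f^R-g\|_1\to0$. Then*

$$\limsup R^{-d}\log\bigl(R^{|\lambda|}\operatorname{vol}A_R\bigr)\le\mathcal E(g).$$

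*Proof.* Note that $R^{|\lambda|}\operatorname{vol}A_R$ is the volume of the set of functions $Rf$, $f\in A_R$. Fix $\beta>0$ and put $\sigma=\log(\Phi(\nabla g)+\beta)$. This function is integrable on $D(g)$.

Almost every interior point $z$ of $D(g)$ is both a point of differentiability of $g$ and a Lebesgue point of $\sigma$. For such $z$, choose $\varepsilon$ so that $Z_L(\nabla g(z),2\varepsilon)\le e^{\sigma(z)L^d}$ for all large $L$.

Let $C$ be a sufficiently small cube centred at $z$, of side $h$. Then $|C|\sigma(z)\le\int_C(\sigma+\beta)$. Choose a lattice cube of side $L=\lfloor Rh\rfloor$ in $RC$. By Lemma 4.1, for large $R$ this cube lies in $\lambda$, and the restrictions to it of the functions $Rf$ have volume at most $e^{\sigma(z)L^d}$.

By Vitali's covering theorem, finitely many disjoint cubes of this kind cover $D(g)$ up to an arbitrarily small measure $\vartheta$. The remaining $(\vartheta+o(1))R^d$ boxes lie on at most $(KR)^{d-1}$ lines. Drop all inequalities between the pieces and apply Lemma 1.4(1) to the remainder. The upper limit is at most

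$$\int_{\bigcup C}(\sigma+\beta)+\vartheta\log\frac{eK^{d-1}}\vartheta.$$

Let $\vartheta\to0$ and then $\beta\to0$. ∎

**Proposition 4.3.** *If $|R^{-1}\lambda\,\triangle\,D(g)|\to0$, then*

$$\liminf R^{-d}\log\bigl(R^{|\lambda|}v(\lambda)\bigr)\ge\mathcal E(g).$$

*Proof.* Put $D=D(g)$ and fix $\gamma>0$. Extend $\min(g,1)$ by zero to an increasing function on $\mathbb R^d$. Mollify it at scale $\eta$ and add $\gamma(x_1+\dots+x_d)$. The result $g_\eta$ is smooth, and its partial derivatives are at least $\gamma$.

As $\eta\to0$, we have $\nabla g_\eta\to\nabla g+(\gamma,\dots,\gamma)$ almost everywhere in $D$. By Fatou's lemma,

$$\liminf_{\eta\to0}\int_D\log\Phi(\nabla g_\eta)\ge\mathcal E(g).\tag{4.2}$$

Fix $\eta$ and $\varepsilon>0$. Take a grid of closed cubes of side $h$ with gaps $4\varepsilon h/\gamma$, and keep those lying in the interior of $D$. For large $R$ they lie in $R^{-1}\lambda$. If $h$ is small, then on each cube $g_\eta$ is within $\varepsilon h$ of its tangent function at the centre.

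On each corresponding lattice cube of side $L=\lfloor Rh\rfloor$, take all increasing functions within $\varepsilon L$ of the rescaled tangent function. Their volume is bounded below by (3.1). Glue them by Lemma 3.1, with $G(x)=Rg_\eta(x/R)$ and $\Delta=2\varepsilon hR$. The resulting functions take values in a fixed interval of length $R(1+O(\gamma+\varepsilon h))$.

Rescale this interval to $[0,R]$. Let $R\to\infty$, then $h\to0$, then $\varepsilon\to0$. The proportion of boxes outside the cubes tends to zero, so the lower limit is at least

$$\int_D\log\Phi(\nabla g_\eta)-O(\gamma),$$

where the constant depends only on $K$ and $d$. Apply (4.2) and let $\gamma\to0$. ∎

## 5. Relaxation Theorem

**Theorem 5.1 (Relaxation Theorem).** *For all $K,\varepsilon>0$ there is $u\in(0,1)$ with the following property. If $n$ is large enough and $\lambda\subset(0,Kn^{1/d}]^d$ is a diagram with $n$ boxes, then*

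$$\mathbb E|\lambda_u\triangle W_d(un)|\le\varepsilon un.$$

Call a profile a *maximizer* if it has the largest entropy among profiles with its domain. This entropy is finite, as comparison with a linear function shows. We shall study maximizers without assuming any smoothness or strict concavity of $\Phi$.

For a profile $g$ put $q=\Phi(\nabla w)/\Phi(\nabla g)\in(0,\infty]$. Let $\mathcal A$ be the class of profiles such that

$$|\{g\le t\}|=t\qquad(0\le t\le1),\tag{5.1}$$

and

$$\int\bigl(\phi'(g)\,w^p+p\,\phi(g)\,w^{p-1}q\bigr)\,dx\le0\tag{5.2}$$

for all $p\ge1$ and all smooth $\phi\ge0$ with compact support in $(0,1)$. Here $0\cdot\infty=0$.

**Lemma 5.2.** *A maximizer with $|D(g)|=1$ belongs to $\mathcal A$.*

*Proof.* Let $\phi$ be smooth with $\phi(0)=\phi(1)=0$. For small $\eta$ of either sign, replacing $g$ by $g+\eta\phi(g)$ on $D(g)$ changes the entropy by $\int_{D(g)}\log(1+\eta\phi'(g))$. Hence $\int_{D(g)}\phi'(g)=0$ for all such $\phi$. This gives (5.1).

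Now let $\phi$ be as in (5.2). For small $\eta>0$, the function $g_\eta=g+\eta\phi(g)w^p$ is a profile with the same domain. Its gradient is

$$(1+\eta\phi'(g)w^p)\,\nabla g+\eta p\,\phi(g)w^{p-1}\,\nabla w,$$

and both coefficients are nonnegative. Superadditivity of $\Phi$ gives

$$0\ge\mathcal E(g_\eta)-\mathcal E(g)\ge\int\log\Bigl(1+\eta\bigl(\phi'(g)w^p+p\,\phi(g)w^{p-1}q\bigr)\Bigr)dx.$$

Divide by $\eta$ and apply Fatou's lemma. ∎

Introduce polar coordinates $x=\tau^{1/d}\theta$, where $\tau=w(x)$ and $w(\theta)=1$. Lebesgue measure becomes $d\tau\,d\theta$, with $d\theta$ a probability measure. Let $\tau_\theta(t)$ be the $\tau$-length of the part of the ray $\theta$ on which $g\le t$. We write $\|\tau(t)\|_p$ for its norm in $L^p(d\theta)$. For $g\in\mathcal A$ we have $\|\tau(t)\|_1=t$, and therefore

$$|\{g\le t\}\triangle\{w\le t\}|=\|\tau(t)-t\|_1\le\bigl(\|\tau(t)\|_2^2-t^2\bigr)^{1/2}.\tag{5.3}$$

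**Lemma 5.3.** *Let $g\in\mathcal A$. For every $p\ge1$, the function $\|\tau(t)\|_{p+1}/t$ is increasing on $(0,1]$. If $\|\tau(t)\|_2/t$ is constant on $[\frac12,1]$, then this constant is 1.*

*Proof.* Let $\dot g=(x\cdot\nabla g)/(x\cdot\nabla w)$ be the derivative of $g$ with respect to $\tau$. By (3.3), $q\ge1/\dot g$. By (5.1) and (5.2), $q$ is finite almost everywhere in $D(g)$.

So, on almost every ray, $g$ has a positive derivative almost everywhere in its domain. On such a ray the inverse function $\tau_\theta$ is absolutely continuous, vanishes at 0, and satisfies $\tau_\theta'(g)=1/\dot g$ almost everywhere.

Put $m(t)=\int\tau_\theta(t)^{p+1}d\theta$. Changing variables along the rays gives

$$\int\phi'(g)w^p\,dx=\frac1{p+1}\int\phi'm'\,dt.$$

Hence (5.2) yields

$$\begin{aligned}-\frac1{p(p+1)}\int\phi'm'\,dt&\ \ge\ \int\phi(g)\,w^{p-1}q\,dx\\&\ \ge\ \iint\phi(t)\,\tau_\theta^{p-1}(\tau_\theta')^2\,d\theta\,dt\\&\ \ge\ \frac1{(p+1)^2}\int\phi\,\frac{(m')^2}m\,dt.\end{aligned}\tag{5.4}$$

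The second step is $q\ge1/\dot g$, and the third is the Cauchy–Schwarz inequality.

Thus $m''\ge\frac p{p+1}(m')^2/m$ as measures on $(0,1)$. This says that $m^{1/(p+1)}$ is convex. It is continuous on $[0,1]$ and vanishes at 0, which proves the first claim.

Now let $p=1$, and suppose that $m(t)$ is proportional to $t^2$ on $[\frac12,1]$. For $\phi$ supported in $(\frac12,1)$, the two ends of (5.4) are equal.

Equality in the third step gives $\tau_\theta'=\tau_\theta/t$ almost everywhere for $\frac12<t<1$. Hence $\{g\le t\}=t^{1/d}D(g)$, up to null sets, for $\frac12\le t\le1$. Put

$$G(x)=\inf\{t>0:x\in t^{1/d}D(g)\}.$$

On the open orthant, $G$ is positive, finite, increasing and homogeneous of degree $d$. It is therefore locally Lipschitz. On the open set $\{\frac12<G<1\}$ we have $g=G$ almost everywhere, and so everywhere by monotonicity.

Equality in the second step and Proposition 3.3 show that $\nabla G$ is proportional to $\nabla w$ almost everywhere on this set. By homogeneity the same holds on the whole orthant. Euler's identity then gives $\nabla\log G=\nabla\log w$, so $G/w$ is constant. Since $|D(g)|=1$, we get $G=w$ and $\|\tau(1)\|_2=1$. ∎

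**Lemma 5.4.** *The set $\mathcal A\cap\mathcal G_K$ is closed.*

*Proof.* Let $g_n\to g$. Condition (5.1) and the first term of (5.2) pass to the limit. Let $U_n,U\ge0$ be the second terms of the integrands in (5.2). We must show that $\liminf\int U_n\ge\int U$.

Let $g$ be differentiable at $z$, with gradient $a$. Let $C$ be a small cube given by Lemma 4.1. Integrating along lines shows that, for large $n$, the average of $\partial_ig_n$ over $C$ is at most $a_i+2\varepsilon$. The function $1/\Phi$ is convex and decreasing. By Jensen's inequality, the average of $1/\Phi(\nabla g_n)$ over $C$ is at least $1/\Phi(a_1+2\varepsilon,\dots,a_d+2\varepsilon)$.

The other factor of $U_n$ is $p\,\phi(g_n)w^{p-1}\Phi(\nabla w)$. By Lemma 4.1 and (3.3), it is uniformly close on $C$ to the value at $z$ of the corresponding factor of $U$.

Fix $M,\beta>0$. It follows that for almost every $z$, and all sufficiently small cubes $C$ centred at $z$,

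$$\liminf\int_CU_n\ge\int_C\bigl(\min(U,M)-\beta\bigr).$$

Apply Vitali's covering theorem, and let $\beta\to0$ and $M\to\infty$. ∎

*Proof of Theorem 5.1.* Put $\Lambda_g(t)=\|\tau(t)\|_2/t\ge1$. We first show that

$$\Lambda_g(t)\to1\quad\text{as } t\to0,\ \text{ uniformly in } g\in\mathcal A\cap\mathcal G_K.\tag{5.5}$$

For $0<T\le1$, define $g^{[T]}(x)=g(T^{1/d}x)/T$ where this is at most 1, and $g^{[T]}(x)=2$ elsewhere. By homogeneity, $g^{[T]}\in\mathcal A$ and $\Lambda_{g^{[T]}}(t)=\Lambda_g(Tt)$.

Letting $p\to\infty$ in Lemma 5.3 gives $\|\tau(T)\|_\infty/T\le w(K,\dots,K)$. Hence all the profiles $g^{[T]}$ lie in one set $\mathcal G_{K'}$, and the functions $\Lambda_g$ are uniformly bounded.

Suppose that $\Lambda_{g_n}(t_n)\ge1+\eta$, with $\eta>0$ and $t_n\to0$. The functions $\Lambda_{g_n}$ are increasing and uniformly bounded. So there are $T_n\in[2t_n,1]$ with

$$\Lambda_{g_n}(T_n)-\Lambda_{g_n}(T_n/2)\to0.$$

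By Lemma 5.4, a subsequence of $g_n^{[T_n]}$ converges to some $g\in\mathcal A$. The quantity $\|\tau(t)\|_2^2=2\int_{\{g\le t\}}w$ passes to the limit. Thus $\Lambda_g(\frac12)=\Lambda_g(1)\ge1+\eta$, contradicting Lemma 5.3. This proves (5.5).

By (5.3) and (5.5) we can choose $u$ so that

$$|\{g\le u\}\triangle\{w\le u\}|\le\varepsilon u/2\qquad\text{for all } g\in\mathcal A\cap\mathcal G_K.\tag{5.6}$$

Take any sequence of diagrams as in the theorem, with $n\to\infty$, and put $R=n^{1/d}$. Pass to a subsequence along which the laws of $f_\lambda^R$ converge weakly on $\mathcal G_K$.

Let $g$ lie in the support of the limit law. Every fixed ball about $g$ has probability bounded away from zero for large $n$. Hence there are balls about $g$ with radii tending to zero and probabilities $e^{-o(n)}$. In particular $R^{-1}\lambda\to D(g)$ in measure, and $|D(g)|=1$. Propositions 4.2 and 4.3 now give

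$$\mathcal E(g)\ge\limsup n^{-1}\log\bigl(R^nv(\lambda)\bigr)\ge\mathcal E(g')$$

for every profile $g'$ with the same domain. So $g$ is a maximizer, and it satisfies (5.6).

The left side of (5.6) is a bounded functional, continuous at every profile satisfying (5.1). Therefore $\limsup n^{-1}\mathbb E|\lambda_u\triangle W_d(un)|\le\varepsilon u/2$ along the subsequence. Since the original sequence was arbitrary, the theorem follows. ∎

## 6. Dimension of skew diagrams and central measures

**Lemma 6.1.** *For $\omega\in\Omega_d$, the set $W_\omega(t)$ is a diagram with $t-o(t)$ boxes, and its uniform measure tends to $\omega$. The set $\Omega_d$ is the set of all limit points of $\omega_\lambda$ as $|\lambda|\to\infty$. In particular it is compact.*

*Proof.* Condition (0.3) shows that $W_\omega(t)$ is an ideal. We have $|W^b(t)|\le\omega(b)t$, with asymptotic equality.

Let $b\ne b'$. If $S(b)=S(b')$, then $W^b(t)$ and $W^{b'}(t)$ are disjoint. Otherwise their intersection lies in a hyperplane section of one of the two Wulff diagrams, so it has size $o(t)$. Likewise, all but $o(t)$ boxes of $W^b(t)$ lie in any given neighbourhood of $b$. This proves the first statement.

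Conversely, let $\omega_\lambda\to\omega$ with $|\lambda|\to\infty$. Then $\omega$ gives no mass to $\mathbb N^d$. For $S=S(b)$, the number of boxes of $\lambda$ in

$$\{x:\ x_i=b_i\text{ for }i\notin S,\ \ x_i>r\text{ for }i\in S\}$$

is a decreasing function of the finite coordinates of $b$. Divide by $|\lambda|$, pass to the limit, and let $r\to\infty$. This gives (0.3). ∎

**Proposition 6.2.** *Let $|\lambda^n|\to\infty$ and $\omega_{\lambda^n}\to\omega$. Write $Q[t]$ for the thinning of a poset $Q$ with parameter $t/|\lambda^n|$. Then*

$$\lim_{t\to\infty}\ \limsup_{n\to\infty}\ \frac1t\,\mathbb E\bigl|\lambda^n[t]\,\triangle\,W_\omega(t)\bigr|=0.\tag{6.1}$$

*Proof.* We omit the index $n$. All estimates are for $t$ large, and then $n$ large in terms of $t$. Since $\mathbb E|\lambda[t]|=t$,

$$\mathbb E|\lambda[t]\triangle W_\omega(t)|=t-|W_\omega(t)|+2\,\mathbb E|W_\omega(t)\setminus\lambda[t]|.$$

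By Lemma 6.1 and the bound $|W^b(t)|\le\omega(b)t$, it suffices to prove that

$$\mathbb E|W^b(t)\setminus\lambda[t]|=o(t)\tag{6.2}$$

for each fixed $b$ with $\gamma=\omega(b)>0$.

Put $S=S(b)$ and $k=|S|$. Consider the filter $F=\{x_i\ge b_i\text{ for }i\notin S\}$ and its ideal $\Sigma=\{x_i=b_i\text{ for }i\notin S\}$. Identify $\Sigma$ with $\mathbb N^k$, so that $\mu=\lambda\cap\Sigma$ is a $k$-dimensional diagram.

By (1.2) we can couple so that both $\mu[t]$ and $\lambda[t]\cap F$ lie in $(\lambda\cap F)[t]$. Theorem 2.1 then gives $\mathbb E|\mu[t]\setminus\lambda[t]|=o(t)$. So it remains to show that

$$\mathbb E|W_k(\gamma t)\setminus\mu[t]|=o(t).\tag{6.3}$$

Fix $0<\varepsilon<1$ and a small $\kappa>0$. For large $T$ put

$$r=\lceil\kappa T^{1/k}\rceil,\qquad F'=\{y\in\mathbb N^k:y_i>r\text{ for all }i\}.$$

The closure of $F'$ in $\overline{\mathbb N}^d$ is an open and closed neighbourhood of $b$. Hence $\lim_n|\mu\cap F'|/|\lambda|\ge\gamma$. Thus $|(\mu\cap F')[T]|$ is binomial, with limiting mean at least $\gamma T$.

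By Theorem 2.1 in dimension $k$, this set can be coupled with $\mu[T]$ so that on average at most $C(2\kappa)^{1/7}T$ of its boxes are missing from $\mu[T]$. Choose $\kappa$ so that this bound is at most $\varepsilon^2\gamma T/4$. The inequalities of Markov and Chebyshev show that, with probability at least $1-\varepsilon$,

$$|\mu[T]\cap F'|\ge(1-\varepsilon)\gamma T,\qquad|\mu[T]|\le2T.\tag{6.4}$$

In a diagram with at most $2T$ boxes, the product of the coordinates of a box is at most $2T$. So its boxes in $F'$ have all coordinates at most $2\kappa^{1-k}T^{1/k}$. Consequently, on the event (6.4), $\mu[T]$ contains a diagram $\nu$ with

$$|\nu|=m=\lfloor(1-\varepsilon)\gamma T\rfloor,\qquad\nu\subset(0,Km^{1/k}]^k,$$

where $K$ depends only on $\varepsilon,\gamma,k$.

Choose $u$ by Theorem 5.1, in dimension $k$, for these $K$ and $\varepsilon$. Take $T=t/u$. Then $\mu[t]$ has the law of $\mu[T]_u$, which can be coupled to contain $\nu_u$. Therefore

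$$\mathbb E|W_k(\gamma t)\setminus\mu[t]|\le\varepsilon\gamma t+\varepsilon um+|W_k(\gamma t)\setminus W_k(um)|\le4\varepsilon t.$$

The first term accounts for the failure of (6.4). This proves (6.3). ∎

**Corollary 6.3.** *Under the same hypotheses, the limits (0.7) exist and depend only on $\omega$. The function $\mu\mapsto s_\mu(\omega)$ is harmonic.*

*Proof.* By Corollary 1.2,

$$\rho\bigl(\lambda^n[1],\,W_\omega(t)_{1/t}\bigr)\le\frac1t\,\mathbb E|\lambda^n[t]\triangle W_\omega(t)|.$$

By (6.1), the laws of $\lambda^n[1]$ form a Cauchy sequence in total variation. Now (1.1) gives the existence of the limits. Interlacing two sequences shows that the limits depend only on $\omega$. Harmonicity follows from the identity $\dim\lambda/\mu=\sum_\nu\dim\lambda/\nu$, valid for $|\lambda|>|\mu|$, with $\nu$ as in (0.2). ∎

Let $P_\omega$ be the corresponding central measure on paths $(\nu(m))$.

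**Theorem 6.4 (Limit Shape Theorem).** *Almost surely under $P_\omega$, we have $|\nu(m)\triangle W_\omega(m)|=o(m)$. In particular $\omega_{\nu(m)}\to\omega$.*

*Proof.* Let $M_t$ be an independent Poisson process of rate 1. By (1.1) and Corollary 6.3, $\lambda^n[t]$ converges in law to $\nu(M_t)$. All moments of $|\lambda^n[t]|$ are bounded in $n$. Hence (6.1) and Corollary 1.3 show that

$$X_t=|\nu(M_t)\triangle W_\omega(t)|$$

has mean $o(t)$ and variance at most $t$.

By Chebyshev's inequality and the Borel–Cantelli lemma, $X_t/t\to0$ almost surely along $t=j^2$. Also $M_t/t\to1$. The families $\nu(m)$ and $W_\omega(m)$ are increasing and have sizes $m+o(m)$, so the convergence extends to all $m$. ∎

**Theorem 6.5.** *Let $|\lambda^n|\to\infty$. The ratios $\dim(\lambda^n/\mu)/\dim\lambda^n$ converge for all $\mu$ if and only if $\omega_{\lambda^n}$ converges. The map $\omega\mapsto(s_\mu(\omega))_\mu$ is a homeomorphism of $\Omega_d$ onto the set of limits.*

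*Proof.* Sufficiency is Corollary 6.3. By Theorem 6.4, the map is injective. So if the ratios converge, then $\omega_{\lambda^n}$ has only one limit point, and it converges by compactness.

Let $\omega^j\to\omega$ in $\Omega_d$, and fix $\mu$. Choose a diagram $\lambda^j$ with at least $j$ boxes, whose uniform measure is within $1/j$ of $\omega^j$ in a fixed metric, and whose ratio is within $1/j$ of $s_\mu(\omega^j)$. Corollary 6.3 applied to these diagrams gives $s_\mu(\omega^j)\to s_\mu(\omega)$. A continuous injection of a compact space into a Hausdorff space is a homeomorphism onto its image. ∎

**Theorem 6.6 (Thoma's theorem in dimension $d$).** *Every harmonic function has a unique representation*

$$\varphi(\mu)=\int_{\Omega_d}s_\mu(\omega)\,\mathsf M(d\omega),\tag{6.5}$$

*where $\mathsf M$ is a probability measure. The ergodic central measures are exactly the measures $P_\omega$.*

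*Proof.* Consider the central measure of $\varphi$, and let $|\mu|=k\le m$. Given $\nu(m),\nu(m+1),\dots$, the probability that $\nu(k)=\mu$ is

$$\dim\mu\;\frac{\dim\nu(m)/\mu}{\dim\nu(m)}.$$

This is a bounded reverse martingale in $m$, so it converges almost surely for all $\mu$. By Theorem 6.5, $\omega_{\nu(m)}$ converges almost surely. Taking expectations gives (6.5), where $\mathsf M$ is the law of the limit.

Conversely, in any representation (6.5), Theorem 6.4 identifies $\mathsf M$ as the law of $\lim\omega_{\nu(m)}$. This proves uniqueness. The extreme points therefore correspond to point masses. ∎

## 7. Diagrams of maximal dimension

**Theorem 7.1.** *Uniformly over diagrams with $n$ boxes,*

$$\frac1n\log\frac{\dim\lambda}{(n!)^{1-1/d}}\le\log\frac{d\,c_d^{1/d}}e-\frac1{2d}\Bigl(\frac{|\lambda\triangle W_d(n)|}n\Bigr)^2+o(1).\tag{7.1}$$

*The maximum of the left side tends to $\log(d\,c_d^{1/d}/e)$.*

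*Proof.* Put $R=n^{1/d}$ and $E(\lambda)=n^{-1}\log(R^nv(\lambda))$. By Stirling's formula, the left side of (7.1) is $E(\lambda)-1/d+o(1)$.

By (3.3), the profile equal to $w$ on $W_d$ has entropy

$$\mathcal E_0=\log(d\,c_d^{1/d})-1+1/d.$$

Choose a diagram with $n$ boxes between $W_d(n)$ and $W_d(n+o(n))$. Proposition 4.3 gives $E(\lambda)\ge\mathcal E_0-o(1)$ for it. This is the required lower bound for the maximum.

Now let $g$ be any profile, and put $\tau_\theta=\tau_\theta(1)$. By (3.3), $\Phi(\nabla g)\le\Phi(\nabla w)\,\dot g$. The integral of $\dot g$ along a ray in $D(g)$ is at most 1. By Jensen's inequality, the integral of $\log\dot g$ along it is at most $-\tau_\theta\log\tau_\theta$. Integrating $\log\Phi(\nabla w)$ explicitly, we obtain

$$\mathcal E(g)\le|D(g)|\,\mathcal E_0-\frac1d\int\tau_\theta\log\tau_\theta\,d\theta.\tag{7.2}$$

Take any sequence of diagrams with $n\to\infty$. Pass to a subsequence such that $E(\lambda)$ has a limit $E\in[-\infty,\infty]$, and $R^{-1}\lambda$ converges locally in measure to an ideal $D$ of the orthant. Then $|D|\le1$. Put $D_K=D\cap(0,K]^d$ and $\vartheta_K=1-|D_K|$. Let $\tau^K_\theta$ be the $\tau$-length of the ray $\theta$ in $D_K$.

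Split $\lambda$ into $\lambda'=\lambda\cap(0,KR]^d$ and the remainder. By compactness of $\mathcal G_K$, along a further subsequence the profiles $f_{\lambda'}^R$ lie with probability $e^{-o(n)}$ in shrinking balls about one profile. Its domain is $D_K$, so Proposition 4.2 and (7.2) apply to $\lambda'$.

Each box of the remainder lies on a line containing more than $KR$ boxes of $\lambda$. So the remainder is a union of at most $dn/(KR)$ chains. Lemma 1.4(1) now gives

$$E\le(1-\vartheta_K)\mathcal E_0-\frac1d\int\tau^K_\theta\log\tau^K_\theta\,d\theta+\vartheta_K\log\frac{ed}{K\vartheta_K}.\tag{7.3}$$

Let $K\to\infty$. The first two terms are bounded above. If $|D|<1$, the last term tends to $-\infty$, so $E=-\infty$.

If $|D|=1$, then $|\lambda\triangle W_d(n)|/n\to|D\triangle W_d|$, and the last term of (7.3) is at most $d/K$. The functions $\tau^K$ increase to a probability density $\tau^\infty$. Fatou's lemma and Pinsker's inequality give

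$$E\le\mathcal E_0-\frac1{2d}\|\tau^\infty-1\|_1^2=\mathcal E_0-\frac1{2d}|D\triangle W_d|^2.$$

In both cases (7.1) holds along the subsequence. Since the original sequence was arbitrary, it holds uniformly. ∎

**Corollary 7.2.** *Fix $\beta>0$, and choose a diagram with $n$ boxes with probability proportional to $(\dim\lambda)^\beta$. Then $|\lambda\triangle W_d(n)|/n\to0$ in probability.*

*Proof.* There are $\exp O(n^{1-1/d})$ diagrams with $n$ boxes [BPA]. Apply Theorem 7.1. ∎

## 8. Concluding remarks

### 1. The Plancherel measure

The Plancherel measure is $P_\omega$ for the point mass $\omega$ at $(\infty,\dots,\infty)$. By Theorem 6.5, it is the local limit of the uniform standard tableau of a box $a_1\times\dots\times a_d$ whenever all the sides tend to infinity, at arbitrary relative rates. By uniqueness, it is invariant under permutations of the coordinates. For example, the entry 2 of such a tableau occupies each of its $d$ possible positions with probability tending to $1/d$.

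### 2. The case $d=2$

By [VK2], $s_\mu(\omega)$ is the Schur function under the Thoma specialization. By [LS] and [VK1], $W_2$ is bounded by the Logan–Shepp–Vershik–Kerov curve. Our proof that the Thoma parameters classify the ergodic central measures uses no characters, symmetric functions or hook formulas.

### 3. Open questions

For $d\ge3$ we have no closed expressions for $\Phi$, $c_d$ or $s_\mu(\omega)$. They are defined by the limits (0.4) and (0.7). Theorem 5.1 is proved by compactness and gives no rate. Theorem 6.4 concerns the volume of a symmetric difference, so it leaves open the asymptotic length of the longest row under the Plancherel measure.
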